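\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathcal C}
\newcommand{\intf}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Smooth rational curves of a given degree]{On the maximal number of smooth rational curves\\ of a given degree on a $K3$ surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find an asymptotic formula, as $d\to\infty$, for the largest number of smooth rational curves of degree exactly $d$ on a smooth complex quartic surface, and more generally on a $K3$ surface of fixed degree. The leading term is an explicit arithmetic factor times $d^{17}/\log d$. We also describe the surfaces that attain it.
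\end{abstract}

\maketitle

\section{Introduction}
A smooth complex quartic surface contains only finitely many smooth rational curves of each degree $d$, and it is a classical problem to find the largest possible number. For $d=1$ the answer is $64$. Here we solve the problem asymptotically for large $d$. It turns out that the answer depends on the arithmetic of $d$, and that the extremal surfaces have discriminant of order $(\log d)^2$ and contain no lines at all.

Fix $n\ge 2$. By a $K3$ surface of degree $2n$ we mean a smooth complex $K3$ surface $X\subset\mathbb P^{n+1}$ whose hyperplane class $h$ is primitive and satisfies $\intf{h,h}=2n$. We write $N(X,d)$ for the number of smooth rational curves of degree $d$ on $X$, and $N_{2n}(d)$ for its maximum over all such $X$.

The equality $N_4(1)=64$ is due to Segre~\cite{Seg} and Rams--Sch\"utt~\cite{RS1}. Degtyarev, Itenberg and Sert\"oz~\cite{DIS} classified the quartics with more than $52$ lines. Shimada and Shioda~\cite{SS} gave an explicit isomorphism from the Fermat quartic, which has $48$ lines, to a quartic with $56$ lines. Thus the count varies among the quartic models of one $K3$ surface. Degtyarev determined $N_{2n}(1)$ in~\cite{Deg1} and proved $N_4(2)\ge 800$ in~\cite{Deg2}. The case where $d$ is fixed and $n$ is large was treated by Miyaoka~\cite{Miy} and Rams--Sch\"utt~\cite{RS2}. For a \emph{fixed} surface, the growth of the number of curves of degree \emph{at most} $d$ in an orbit of the automorphism group was studied by Baragar~\cite{Bar} and Dolgachev~\cite{Dol}; see also~\cite{OS}. In our problem the surface varies with $d$, and only one degree is counted.

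To state the result, consider a pair $(P,h)$, where $P$ is an even positive-definite lattice of rank $3$ and $h\in P$ is primitive with $\intf{h,h}=2n$. Let $\nu$ be the least positive integer with $\nu h/2n\in P^\vee$. It divides $2n$, and every divisor of $2n$ occurs for some pair. For $m\in\nu\Z$ we put
\begin{equation}\label{eq:A}
A(m):=\sum_{j\ge1}j^{-10}\,\#\Bigl\{z\in P/jP\ \Big|\ \tfrac12\intf{z,z}+\tfrac{m}{2n}\intf{h,z}\equiv1\bmod j\Bigr\},
\end{equation}
so that $1\le A(m)\le\zeta(7)<1.0084$. Let $\bar A$ be the mean value of $A$ on $\nu\Z$. We put $\sigma(m):=\nu A(m)/\bar A$ for $m\in\nu\Z$, and $\sigma(m):=0$ otherwise. Finally, let
$$
\mathfrak S_n(d):=\sup_{(P,h)}\sigma(d).
$$
Then we have $\zeta(7)^{-1}\le\mathfrak S_n(d)/\gcd(d,2n)\le\zeta(7)$.

\begin{theorem}\label{thm:main}
As $d\to\infty$, we have
$$
N_{2n}(d)\ \sim\ \frac{\mathfrak S_n(d)}{24310\,e\,n^9}\cdot\frac{d^{17}}{\log d},
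$$
where $e=2.718\dots$. In particular, the maximal number of smooth rational curves of degree $d$ on a smooth quartic surface is asymptotic to
$$
\frac{\mathfrak S_2(d)}{12446720\,e}\cdot\frac{d^{17}}{\log d}.
$$
\end{theorem}

A surface $X$ of Picard number $20$ determines a pair $(P,h)$, in which $P$ is the primitive closure in $H^2(X,\Z)$ of the sum of $\Z h$ and the transcendental lattice $T_X$.

\begin{theorem}\label{thm:ext}
Let $X_d$ be $K3$ surfaces of degree $2n$ such that $N(X_d,d)\sim N_{2n}(d)$. Then the following hold.
\begin{itemize}
\item[(1)] For large $d$, the Picard number of $X_d$ is $20$, and the greatest common divisor of the degrees of all curves on $X_d$ is $\gcd(d,2n)$.
\item[(2)] We have $\det T_{X_d}\sim(\tfrac{40\pi}{3}\bar A\log d)^2$, where $\bar A$ is computed from the pair of $X_d$. Hence $1754<\det T_{X_d}/(\log d)^2<1785$ for large $d$.
\item[(3)] The least degree of a smooth rational curve on $X_d$ tends to infinity.
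\end{itemize}
\end{theorem}

\begin{remark}
The ratio $N_4(d)\log d/d^{17}$ has no limit. Up to one percent, its limit points for odd $d$, for $d\equiv2\bmod4$ and for $d\equiv0\bmod 4$ are in the proportion $1:2:4$. Our method is asymptotic, and gives nothing for small values such as $d=2$.
\end{remark}

A $(-2)$-vector is the class of a smooth rational curve if the perpendicular from $h$ to its mirror meets no other mirror. This perpendicular has length about $\log d$. We show that a random geodesic segment of that length avoids all mirrors with probability about $e^{-\theta\log d}$, where $\theta$ is the density of the mirrors. This is the behavior of a Poisson hyperplane process; see~\cite{BJST,BHT}. The factor $1/(e\log d)$ is the maximum of $\theta e^{-\theta\log d}$.

The main difficulty is to pass from random segments to the sparse set of perpendiculars of one fixed degree. For this we cut each perpendicular at its midpoint, which turns the degree into a bilinear form, and apply the circle method. The idea of producing bilinear forms by cutting orbits is due to Bourgain and Kontorovich~\cite{BK}. For the lower bound we average over the projective models of a single $K3$ surface, so that we exploit the phenomenon studied in~\cite{SS}.

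Section~\ref{sec:prelim} fixes notation and counts all $(-2)$-vectors of a given degree. Section~\ref{sec:mirrors} treats random segments. The circle method is carried out in Section~\ref{sec:fixed}, and the two theorems are proved in Section~\ref{sec:proofs}.

\section{Preliminaries on lattices}\label{sec:prelim}
The letters $C$ and $c$ denote positive constants, large and small respectively, that may change from line to line. These and all implied constants depend only on $n$ and on a parameter $\varepsilon$ introduced later, and never on $X$. A constant in $O(\varepsilon)$ depends only on $n$.

Let $S$ be the N\'eron--Severi lattice of $X$, and let $S_0:=h^\perp\subset S$. We put $\deg v:=\intf{v,h}$. A \emph{root} is a vector $r\in S$ with $\intf{r,r}=-2$, and $R(m)$ denotes the number of roots of degree $m$. Let $\HH$ be the hyperbolic space of rays in the positive cone of $S\otimes\R$, and let $o\in\HH$ be the ray of $h$. The hyperplane $r^\perp\subset\HH$ is the \emph{mirror} of the root $r$. The mirrors cut $\HH$ into closed convex \emph{chambers}, one of which is given by the nef cone.

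For a root $r$ of degree $d>0$, let $I(r)$ be the closed segment from $o$ to the nearest point of $r^\perp$. This point is the ray of $f_r:=h+\frac d2r$.

\begin{lemma}\label{lem:crit}
If $r$ is the class of a smooth rational curve, then $I(r)$ lies in the nef chamber. If not, then $I(r)$ meets a mirror other than $r^\perp$.
\end{lemma}
\begin{proof}
In the first case $f_r$ is nef. In the second case, an effective divisor of class $r$ has a component whose class $r'$ is a root with $\intf{r,r'}<0$ and $0<\deg r'<d$. If $\intf{r,r'}\le-2$, then $\intf{f_r,r'}<0$. If $\intf{r,r'}=-1$, then $r-r'$ is also a root of positive degree, and $\intf{r,r-r'}=-1$. One of $r'$ and $r-r'$ has degree at most $d/2$, and its product with $f_r$ is not positive.
\end{proof}

We will use the following properties of a Minkowski-reduced basis $b_1,\dots,b_k$ of a lattice in Euclidean space. The product $\prod|b_i|$ is comparable to the covolume, and the $i$th coordinate of a vector $s$ is $O(|s|/|b_i|)$.

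\begin{lemma}\label{lem:slice}
The number of $v\in S$ of degree $m\ge1$ with $\intf{v,v}\in\{0,-2\}$ is $O(m^{16+o(1)})$ if $\operatorname{rank}S\le19$. If $\operatorname{rank}S=20$, it is $O(m^{16+o(1)}(1+m|\det S|^{-1/38}))$.
\end{lemma}
\begin{proof}
The vector $s=2nv-mh\in S_0$ determines $v$. Its length is $O(m)$ and takes one of two values. Write $s$ in a reduced basis of $S_0$. Only basis vectors of length $O(m)$ occur. Once all but the first two coordinates are fixed, we are left with a definite binary quadratic equation with coefficients $O(m^C)$, which has $O(m^{o(1)})$ solutions by the divisor bound. If $S_0$ has rank $19$, we also use $|b_{19}|\gg|\det S|^{1/38}$.
\end{proof}

Until the end of Section~\ref{sec:fixed} we assume that $\operatorname{rank}S=20$. Let $(P,h)$ be the pair of $X$, and put
$$
D:=\det T_X,\qquad \theta:=\frac{40\pi}{3}\cdot\frac{\bar A}{\sqrt D},\qquad \gamma_n:=\frac1{24310\,n^9}.
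$$
Let $U$ be the hyperbolic plane, and let $E_8$ be negative-definite. By~\cite{Nik}, the lattice $S$ is isomorphic to $U\oplus E_8^2\oplus T_X(-1)$ and is unique in its genus. Since $\Z h\oplus T_X$ has index $\nu$ in $P$, we have
$$
|\det S_0|=\det P=2nD/\nu^2.
$$
The projection $H^2(X,\Z)\to P^\vee$ is surjective, and $S$ is the preimage of $\Q h\cap P^\vee$. Hence $\deg S=\nu\Z$. Let $s_{18}=2^{10}\pi^9/17!!$ be the area of the unit $18$-sphere. From $\zeta(8)=\pi^8/9450$ we obtain
\begin{equation}\label{eq:theta}
\theta=\frac{24310}{2^{9}}\cdot\frac{s_{18}\,\bar A}{\zeta(8)\sqrt D}.
\end{equation}
All local densities below refer to the quadratic form $\frac12\intf{v,v}$.

\begin{lemma}\label{lem:R}
{\rm(1)} We have $R(m)=\gamma_n\,\sigma(m)\,\theta\, m^{17}+O(D^Cm^{17-c})$.

{\rm(2)} The product of the local densities of the roots of $S$ is $\bar A/\zeta(8)$.

{\rm(3)} For $k\le2$, the product of the local densities for the representations of a $k\times k$ Gram matrix by $S$ or by $S_0$ is bounded by an absolute constant.
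\end{lemma}
\begin{proof}
Gluing $P$ and $P(-1)$ along the diagonal and adding $E_8^2$, we get a primitive embedding of $P$ into the $K3$ lattice. Over $\Z_p$ it is equivalent to the given one, by Witt's theorem for unimodular quadratic modules~\cite[\S4]{Kne}. Also $E_8^2\cong U^8$ over $\Z_p$. Thus the vectors of $H^2(X,\Z_p)$ are the triples $(y,y+z,u)$ with $y\in P^\vee\otimes\Z_p$, $z\in P\otimes\Z_p$ and $u\in U^8\otimes\Z_p$. The roots of degree $m\in\nu\Z$ are given by $y=mh/2n$ and
$$
\tfrac12\intf{u,u}=\tfrac12\intf{z,z}+\tfrac m{2n}\intf{h,z}-1 .
$$
The density with which $U^8$ represents $a\in\Z_p$ is $(1-p^{-8})\sum_{p^i\mid a}p^{-7i}$. Hence the singular series for $R(m)$ is $A(m)/\zeta(8)$. Averaging over $y$ gives (2).

For (1) we may assume that $\nu\mid m$. The roots of degree $m$ correspond to the vectors of squared length $2+m^2/2n$ in a coset of $S_0$. In a reduced basis, they are the solutions of an equation $F(x)=a$ in a box of size $O(m)$, where $F$ is an integral quadratic polynomial in $19$ variables with non-degenerate quadratic part and coefficients $O(D)$. By~\cite[Section~2]{vI}, the number of solutions is the product of the singular series and the singular integral, up to $O(D^Cm^{17-c})$. Up to the same error, the singular integral is $s_{18}(m^2/2n)^{17/2}|\det S_0|^{-1/2}$. Now (1) follows from~\eqref{eq:theta}.

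For (3), write a local density as a sum of normalized Gauss sums, indexed by the symmetric $k\times k$ matrices over $\Q_p/\Z_p$. For a matrix of order $p^j$, each summand $U$ contributes a factor of absolute value at most $p^{-j}$. Both lattices contain $U^8$ over $\Z_p$, so the density is at most $1+\sum_{j\ge1}p^{3j-8j}$.
\end{proof}

\section{The mirrors of a singular $K3$ surface}\label{sec:mirrors}
Choose an orthogonal basis $e_0,\dots,e_{19}$ of $V:=S\otimes\R$ such that $h=\sqrt{2n}\,e_0$ and $\intf{e_i,e_i}=-1$ for $i\ge1$. Let $|\cdot|$ be the Euclidean norm in this basis. Let $G$ be the identity component of $\mathrm O(V)$, acting from the left, with a left-invariant Riemannian metric. Let $K\cong\mathrm{SO}(19)$ be the stabilizer of $o$, with Haar probability measure $dk$. Let $a_t\in G$ be the element that multiplies $e_0\pm e_1$ by $e^{\pm t}$ and fixes $e_2,\dots,e_{19}$. We put $x_t(k):=ka_to$.

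A root of degree $m>0$ can be written as
$$
r=\sqrt2\,k_ra_{t(m)}e_1,\qquad k_r\in K,\qquad \sinh t(m)=\frac m{2\sqrt n},
$$
and then $I(r)=\{x_t(k_r)\mid 0\le t\le t(m)\}$. Only the \emph{direction} $k_re_1$ is determined by $r$, and every function that we evaluate at $k_r$ depends only on the direction.

Let $\Gamma:=G\cap\mathrm O(S)$, let $\Gamma(q)$ be its principal congruence subgroup of level $q$, and let $\mu$ be the invariant probability measure on $\Gamma(q)\backslash G$. We put
$$
\lambda(go):=\min\{\,|g^{-1}v|\mid v\in S,\ v\ne0\,\}.
$$
The function $\log\lambda$ on $\HH$ is $\Gamma$-invariant and $1$-Lipschitz.

\subsection{Mean values}
\begin{lemma}\label{lem:mean}
Let $g\in\Gamma\backslash G$ be distributed according to $\mu$, and consider the geodesic $t\mapsto ga_to$. Let $0<\delta\le1$.
\begin{itemize}
\item[(1)] The expected number of mirrors met in a time interval of length $l$ is $\theta l$.
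\item[(2)] Given two time intervals of length $1$, the expected number of pairs of distinct mirrors, one met in each interval, is $O(\theta^2)$.
\item[(3)] The probability that $go$ is within $\delta$ of a mirror is $O(\delta)$.
\item[(4)] The probability that $\lambda(go)\le\delta$ is $O(\delta^{18})$.
\end{itemize}
Moreover, we have $\vol(\Gamma(q)\backslash G)\ll(qD)^C$.
\end{lemma}
\begin{proof}
We use the Siegel--Weil formula~\cite{Weil} in the following form. For $k\le2$, let $V_B$ be the manifold of linearly independent $k$-tuples in $V$ with Gram matrix $B$. Let $d_Bv$ be the Lebesgue measure divided by the differentials of the functions $\frac12\intf{v_i,v_i}$ and $\intf{v_1,v_2}$. Since $S$ is unique in its genus and $\mathrm O(S)$ meets every component of $\mathrm O(V)$, we have
$$
\int\sum_{v\in S^k\cap V_B}\varphi(g^{-1}v)\,d\mu(g)=\alpha(B)\,D^{-k/2}\int_{V_B}\varphi\,d_Bv\qquad(\varphi\ge0).
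$$
Here $\alpha(B)$ is the product of the analogous $p$-adic volumes. By Lemma~\ref{lem:R}, it is bounded, and it equals $\bar A/\zeta(8)$ for a single root. This gives (3). It also gives (4), because a vector $v\in S$ with $|g^{-1}v|\le1$ is isotropic.

For (1), represent a hyperplane by $v=\sqrt2(\sinh t,\,u\cosh t)$, where $t>0$ and $u$ is a unit vector of $\R^{19}$. Then $d_Bv=2^9s_{18}\cosh^{18}t\,dt\,du$, where $du$ has mass $1$. The hyperplane is met in the time interval $[0,l]$ if and only if $\tanh t\le u_1\tanh l$. By invariance the expectation is linear in $l$, so we may compute it as $l\to0$. Since $\int\max(u_1,0)\,du=24310/2^{18}$, the result is~\eqref{eq:theta}.

For (2), a hyperplane met at time $s$ is represented by $v=\sqrt{2-|y|^2}\,a_se_1+y$, where $y\perp e_0,e_1$ and $|y|\le\sqrt2$, and the measure is a constant multiple of $ds\,dy$. For two such vectors we have
$$
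\intf{v,v'}=-\sqrt{(2-|y|^2)(2-|y'|^2)}\,\cosh(s-s')-y\cdot y'.
$$
Fix everything except the direction of $y'$. Then $\intf{v,v'}$ has density $O(1/(|y||y'|))$ on an interval containing at most five integers. As $1/(|y||y'|)$ is integrable, the sum of the real volumes over all $B$ is $O(1)$.

By (4), at least half of $\Gamma\backslash G$ satisfies $\lambda(go)\ge c$. There $g^{-1}S$ has a basis of vectors of length $O(\sqrt D)$, whose Gram matrix has $O(D^C)$ possible values. If $g$ and $g'$ give the same Gram matrix, then $g^{-1}\gamma g'$ has norm $O(D^C)$ for some $\gamma\in\mathrm O(S)$. Hence $\vol(\Gamma\backslash G)\ll D^C$. Finally $[\Gamma:\Gamma(q)]\le q^{400}$.
\end{proof}

\subsection{Mixing}
The positive spectrum of the Laplacian on $\Gamma(q)\backslash\HH$ is bounded below by an absolute constant~\cite{CLPS,EGM}. By~\cite[Section~2]{Sha}, it follows that
\begin{equation}\label{eq:mix}
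\int f_1(xg)f_2(x)\,d\mu(x)=\int f_1\,d\mu\int f_2\,d\mu+O\bigl(\|g\|^{-c}\,\|f_1\|_*\|f_2\|_*\bigr)
\end{equation}
for smooth functions on $\Gamma(q)\backslash G$, uniformly in $S$ and $q$. Here $\|\cdot\|_*$ is an $L^2$-Sobolev norm of fixed order. By smoothing, the same holds with error $O(B^C\|g\|^{-c})$ for $B$-Lipschitz functions bounded by $B$, where $B\ge1$.

The next proof combines the thickening argument of~\cite{EM} with the averaging argument of~\cite{BEG}.

\begin{lemma}\label{lem:dec}
Let $B\ge qD$ and $L\ge1$. Let $f\colon\Gamma(q)\backslash G\to[-1,1]$ be $B$-Lipschitz, and let $F\colon K\to[-1,1]$ be $L$-Lipschitz. Then, for $t\ge0$, we have
$$
\int_KF(k)f(ka_t)\,dk=\int_KF\,dk\int f\,d\mu+O\bigl(B^C(Le^{-t})^c\bigr).
$$
\end{lemma}
\begin{proof}
First let $F=1$. Write $G=KG_-$, where $G_-$ is generated by the $a_s$ and by the horospherical subgroup contracted by $u\mapsto a_{-t}ua_t$. Let $\beta\ge0$ be a left $K$-invariant bump function on $G$ of integral $1$, supported on the elements $ku$ with $u\in G_-$ within $\delta$ of $1$. Then
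$$
\int_Kf(ka_t)\,dk=\int_G\beta(g)f(ga_t)\,dg+O(B\delta).
$$
The points of $\Gamma o$ are uniformly separated, because $\intf{h,\gamma h}\in\Z$, and their stabilizers have bounded order. Hence $\vol(\Gamma(q)\backslash G)\sum_{\gamma\in\Gamma(q)}\beta(\gamma g)$ has size and Lipschitz constant $O((B/\delta)^C)$. Apply~\eqref{eq:mix}, and take for $\delta$ a small power of $e^{-t}$.

In general we may assume that $\int f\,d\mu=0$ and $L\le e^t$. Choose a non-zero $E$ in the Lie algebra of $G$ with $a_{-t}Ea_t=e^tE$. Then $E-E^{\mathsf T}$ lies in the Lie algebra of $K$. Let $l$ be a small power of $e^t/L$. Substitute $k\exp(se^{-t}(E-E^{\mathsf T}))$ for $k$, and average over $0\le s\le l$. We get
$$
\int_KF(k)f(ka_t)\,dk=\int_KF(k)f_l(ka_t)\,dk+O(Lle^{-t}+Bl^Ce^{-2t}),
$$
where $f_l(x):=l^{-1}\int_0^lf(x\exp(sE))\,ds$. By the Cauchy--Schwarz inequality and the case $F=1$, the square of the integral on the right is at most
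$$
\int f_l^2\,d\mu+O((Bl)^Ce^{-ct}).
$$
By~\eqref{eq:mix}, we have $\int f_l^2\,d\mu\ll B^Cl^{-c}$.
\end{proof}

\subsection{Segments that meet no mirror}
Fix $0<\varepsilon<1/10$, let $d$ be large, and put
$$
\tau:=t(d)=\log d+O(1),\qquad Z:=\tau^{10},\qquad w:=(\log\tau)^2.
$$
\emph{Until the end of Section~\ref{sec:fixed} we assume that $D\le\tau^3$.} Thus $\tau^{-3/2}\ll\theta\ll1$.

For $x,y\in\HH$, with $\CC$ running over the chambers, we put
\begin{align*}
\Xi^+(x,y)&:=\max_{\CC}\,\max\{0,\ 1-Z\max(\dist(x,\CC),\dist(y,\CC))\},\\
\Xi^-(x,y)&:=\max_{\CC}\,\min\{1,\ Z\dist(x,\HH\setminus\CC),\ Z\dist(y,\HH\setminus\CC)\}.
\end{align*}
These functions are $\Gamma$-invariant and $Z$-Lipschitz in each variable. They bound from above and from below the indicator of the event that no mirror meets the segment $[x,y]$. They agree with it unless $x$ or $y$ is within $1/Z$ of a mirror. To cut off the cusps we use
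$$
\kappa(x):=\min\{1,\max\{0,\log(Z\lambda(x))\}\}.
$$
Let $\omega\colon K\to[0,1]$ be a $Z$-Lipschitz function of the direction. For $\Xi\in\{\Xi^+,\Xi^-,1\}$ we define
\begin{equation}\label{eq:F}
F_\Xi(k):=\omega(k)\;\Xi(x_{\varepsilon\tau},x_{\tau/2})\;\kappa(x_{\tau/2})\;\Xi(x_{\tau/2},x_{(1-\varepsilon)\tau}),\qquad x_t=x_t(k).
\end{equation}

\begin{proposition}\label{prop:poisson}
We have $\int F_1\,dk=\int\omega\,dk+O(1/Z)$. For $\Xi=\Xi^\pm$ we have
$$
\theta\int_KF_\Xi\,dk=\theta\,e^{-(1-2\varepsilon)\theta\tau}\int_K\omega\,dk+o(1/\tau).
$$
\end{proposition}
\begin{proof}
Let $t\ge\varepsilon\tau/2$. By Lemma~\ref{lem:mean}, and Lemma~\ref{lem:dec} applied to Lipschitz majorants, the set of $k$ for which $x_t$ is within $1/Z$ of a mirror or $\kappa(x_t)\neq1$ has measure $O(1/Z)$. This proves the first claim. It also allows us to exchange the indicator for a segment with $\Xi^\pm$ at the cost of $O(1/Z)$, which we do whenever we apply Lemma~\ref{lem:dec} below.

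Let $\phi_t(k)$ be $\omega(k)$ times the indicator that no mirror is met in the time interval $[\varepsilon\tau,t]$, with $\phi_t=\omega$ for $t\le\varepsilon\tau$. Put $p_t:=\int\phi_t\,dk$, so that $\int F_\Xi\,dk=p_{(1-\varepsilon)\tau}+O(1/Z)$. Let $\xi_t(k)$ be the indicator that some mirror is met in $[t,t+1]$. It is the value at $ka_t$ of a function on $\Gamma\backslash G$. By Lemma~\ref{lem:mean} (1) and (2), the mean $\theta'$ of this function satisfies $\theta'=\theta+O(\theta^2)$, and also $\theta'\gg\theta$ by the Cauchy--Schwarz inequality.

For $t\ge\varepsilon\tau$ we have $p_t-p_{t+1}=\int\phi_t\xi_t\,dk$. The event that mirrors are met both in $[t-w,t]$ and in $[t,t+1]$ has measure $O(\theta^2w+1/Z)$. Indeed, this follows from Lemma~\ref{lem:mean} (2) and Lemma~\ref{lem:dec} with $F=1$ and $B=CZe^{w}$. Next, Lemma~\ref{lem:dec} with $L=CZe^{t-w}$ and $B=CZ$ gives
\begin{equation}\label{eq:indep}
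\int\phi_{t-w}\,\xi_t\,dk=\theta'p_{t-w}+O(1/Z).
\end{equation}
Since $p_{t-w}-p_t\ll\theta w$ and $1/Z\ll\theta^2$, we obtain
$$
p_{t+1}=(1-\theta)p_t+O(\theta^2w).
$$
If $\theta\le\tau^{-3/4}$, iteration gives $p_{(1-\varepsilon)\tau}=e^{-(1-2\varepsilon)\theta\tau}\int\omega\,dk+O(\theta w)$, and we have $\theta^2w=o(1/\tau)$.

If $\theta>\tau^{-3/4}$, choose $\gg\tau/w$ unit intervals in $[\varepsilon\tau,(1-\varepsilon)\tau]$ separated by gaps of length $w$. Applying Lemma~\ref{lem:dec} to them one at a time, as in~\eqref{eq:indep}, we find
$$
p_{(1-\varepsilon)\tau}\le(1-\theta')^{c\tau/w}+O(\tau/Z)\ll\tau^{-9}.
$$
Hence both sides of the asserted formula are $o(1/\tau)$ in this case.
\end{proof}

\section{The roots of a fixed degree}\label{sec:fixed}
The aim of this section is the following result.

\begin{proposition}\label{prop:fixed}
For each function $F=F_\Xi$ in~\eqref{eq:F}, we have
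$$
\sum_{\deg r=d}F(k_r)=\gamma_n\,\sigma(d)\,\theta\,d^{17}\int_KF\,dk+O(d^{17}/Z).
$$
\end{proposition}

Note that $F$ varies on the angular scale $d^{-1+\varepsilon}$. For small $\varepsilon$, most caps of this size contain no root of degree $d$. Thus the product structure of $F$ is essential.

\subsection{Two estimates}
The first estimate averages over the degree.

\begin{lemma}\label{lem:prog}
There exists $c>0$ with the following property. Let $F$ be an $O(d^{1-\varepsilon/2})$-Lipschitz function of the direction such that $F=O(1)$ and $\int F\,dk=0$. For $q\le d^c$, $b\in\Z$ and an interval $J\subset[d/2,2d]$, we have
$$
\sum_{\deg r\in J,\ \deg r\equiv b\ (q)}F(k_r)\ll d^{18-c}.
$$
\end{lemma}
\begin{proof}
Let $\eta$ be a small negative power of $d$, and put $\varphi(v):=\max\{0,1-|v-\sqrt2e_1|/\eta\}$. With $r$ running over the roots of degree $\equiv b\bmod q$, we put
$$
f(g):=\max_r\varphi(g^{-1}r),\qquad \tilde f(g):=\sum_r\varphi(g^{-1}r).
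$$
The function $f$ is $\Gamma(q)$-invariant and $O(1/\eta)$-Lipschitz. By Lemma~\ref{lem:dec},
\begin{equation}\label{eq:prog}
\int_{t(J)}e^{18t}\int_KF(k)f(ka_t)\,dk\,dt\ll(qD/\eta)^Cd^{18-c\varepsilon}.
\end{equation}

Consider the same integral with $\tilde f$ in place of $f$. Let $s=t(\deg r)$, and let $y$ be the component of $k^{-1}r$ orthogonal to $e_0$ and $e_1$. The term of $r$ vanishes unless $|t-s|\ll\eta$ and the angle between $ke_1$ and $k_re_1$ is $O(\eta/d)$. In that range we have $F(k)=F(k_r)+O(d^{-\varepsilon/2})$ and
$$
a_{-t}k^{-1}r=\sqrt{2-|y|^2}\,a_{s'-t}e_1+y,\qquad s'=s+O(\eta^2),
$$
where $s'$ does not depend on $t$. The image of $dk$ is a constant multiple of $e^{-18s}(1+O(\eta))\,dy$. Hence the term of $r$, integrated over all $t$, is $\Omega\cdot(F(k_r)+O(\eta))$, where $\Omega\asymp\eta^{19}$ does not depend on $r$. By Lemma~\ref{lem:R}, there are $O(d^{18})$ roots in question, and $O(\eta d^{18})$ of them have degree within $O(\eta d)$ of an end of $J$. So the integral with $\tilde f$ is $\Omega$ times the required sum, up to $O(\Omega\eta d^{18})$.

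It remains to compare $f$ with $\tilde f$. Suppose that two roots $r\ne r'$ contribute at the same point $ka_t$. The integer $\intf{r,r'}$ is close to $-2$, and hence equal to it. Thus $r-r'$ is isotropic, orthogonal to $r$, and of degree $O(\eta d)$. Let $z$ be a primitive isotropic vector of degree $m$, where $0<m\ll\eta d$. The definite lattice $z^\perp/\Z z$ has $O(1)$ roots, so $z^\perp$ contains $O(d/m)$ roots of degree $O(d)$. By Lemma~\ref{lem:slice}, the number of roots $r$ as above is therefore
$$
\ll\sum_{m\ll\eta d}m^{17+o(1)}\,d/m\ll\eta d^{18}.
$$
Replacing $\tilde f$ by $f$ thus costs $O(\Omega\eta d^{18})$, and the lemma follows from~\eqref{eq:prog}.
\end{proof}

We put $M:=\sqrt d$ and $\chi(x):=\exp(2\pi\sqrt{-1}\,x)$.

\begin{lemma}\label{lem:bil}
Suppose that $\lambda(go)\ge1/Z$. Let $a(x)$ and $b(y)$ be bounded by $1$, and supported on the vectors $x,y\in S$ with $\intf{x,x}=2n$, $\intf{y,y}=-2$ and $|g^{-1}x|,|g^{-1}y|\ll M$. Let $\alpha=l/q+\beta$, where $\gcd(l,q)=1$, $q\le M$ and $|\beta|\le1/(qM)$. Put $\Delta:=q(1+d|\beta|)$. Then
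$$
\sum_{x,y}a(x)b(y)\chi(\alpha\intf{x,y})\ll d^{18+o(1)}\Delta^{-8}.
$$
\end{lemma}
\begin{proof}
A reduced basis of $g^{-1}S$ identifies $S$ with $\Z^{20}$ in such a way that the Gram matrix $\mathsf G$ has entries $O(\tau^C)$, and $x,y$ have coordinates $O(\tau^CM)$. Put $x^*:=\mathsf Gx$. Each of $x^*$ and $y$ lies on a level set of a non-degenerate quadratic form with coefficients $O(\tau^C)$.

On such a level set, consider the points of size $O(\tau^CM)$ that lie in one residue class modulo $q$ and in one box of side $O(\tau^CqM/\Delta)$. Their number is $O(d^{o(1)}(M/\Delta)^{18})$. To see this, diagonalize the form by an integral substitution with entries $O(\tau^C)$, and choose two diagonal coefficients of the same sign. Since $\Delta\le2M$, each of the other $18$ coordinates takes $O(\tau^CM/\Delta)$ values. The divisor bound applies to the remaining two. In the same way, the total number of points is $O(d^{o(1)}M^{18})$.

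Now we use the double large sieve~\cite[Lemma~2.4]{BI}. It states that, for finite families of vectors in $\R^k$ with $|u_i|\le U_i$ and $|v_i|\le V_i$, and coefficients bounded by $1$,
$$
\Bigl|\sum a(u)b(v)\chi(u\cdot v)\Bigr|^2\ll_k N_1N_2\prod_i(1+U_iV_i).
$$
Here $N_1$ counts the pairs with $|u_i-u'_i|\le1/(2V_i)$ for all $i$, and $N_2$ counts the pairs with $|v_i-v_i'|\le1/(2U_i)$ for all $i$. We take $k=40$ and
$$
u=(\{lx^*/q\},\ \beta x^*),\qquad v=(q\{y/q\},\ y),
$$
where the braces denote fractional parts. We use $(U_i,V_i)=(1,q)$ for $i\le20$, and $(U_i,V_i)=(\tau^C\Delta/(qM),\,\tau^CM)$ for $i>20$. The pairs counted by $N_1$ and $N_2$ come from vectors $x^*$, respectively $y$, that are congruent modulo $q$ and differ by $O(\tau^CqM/\Delta)$. Hence $N_1,N_2\ll d^{o(1)}M^{36}\Delta^{-18}$, while the product over $i$ is $O(\tau^C\Delta^{20})$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:fixed}}
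\emph{Step 1: a weight with bilinear structure.}
Put $\delta:=Z^{-2}$ and $y_0:=\sqrt2a_{\tau/2}e_1$, and let
$$
\varphi(y):=\max\{0,\ 1-|y-y_0|/(\delta M)\}.
$$
For $g\in G$ and $r\in V$ with $\intf{r,r}=-2$, let $z(g,r)$ be the point at distance $(\frac12-\varepsilon)\tau$ from $go$ on the perpendicular towards $r^\perp$. It is well defined when $\varphi(g^{-1}r)\ne0$. We put
$$
H(k):=\omega(k)\,\Xi(x_{\varepsilon\tau},x_{\tau/2}),\qquad
b(g,r):=\kappa(go)\,\Xi(go,z(g,r))\,\varphi(g^{-1}r).
$$
Note that $b(\gamma g,\gamma r)=b(g,r)$ for $\gamma\in\Gamma$. Let $du$ be the normalized Haar measure on the ball of radius $\delta^2$ around $1\in G$, and define
$$
W(r):=\frac1\psi\iint H(k)\,b(ka_{\tau/2}u,r)\,du\,dk.
$$
Here $\psi$ is the value of $\iint\varphi((ka_{\tau/2}u)^{-1}r)\,du\,dk$ for $\deg r=d$.

The integrand vanishes unless $a_{-\tau/2}k^{-1}r=y_0+O(\delta M)$. This forces $\deg r=d(1+O(\delta))$, and it forces the angle between $ke_1$ and $k_re_1$ to be $O(\delta/M)$. Conversely, if $\deg r=d$ and the angle is at most $c\delta/M$, the value of $\varphi$ is at least $1/2$. Hence $\psi\asymp(\delta/M)^{18}$ and $W=O(1)$.

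Suppose that $\deg r=d$, and that the integrand is non-zero at $g=ka_{\tau/2}u$. Then $x_t(k)$ is within $O(\delta)$ of $x_t(k_r)$ for $t\le\tau/2$. Hence $go$ is within $O(\delta)$ of $x_{\tau/2}(k_r)$, and $z(g,r)$ is within $O(\delta)$ of $x_{(1-\varepsilon)\tau}(k_r)$. The same holds wherever the factor $\varphi$ is non-zero. Therefore
\begin{equation}\label{eq:WF}
W(r)=F(k_r)+O(1/Z)\qquad\text{if }\deg r=d.
\end{equation}

Write $W(k_0,t)$ for the value of $W$ at $k_0r_t$, where $r_t=\sqrt2a_te_1$. Substitute $k=k_0k'$, and put $g'=k'a_{\tau/2}u$. Then $k_0$ enters only through $\omega(k_0k')$ and by moving points at distance at most $(1-\varepsilon)\tau+O(1)$ from $o$. So $W$ is $O(Zd^{1-\varepsilon})$-Lipschitz in $k_0$. The variable $t$ enters only through $y=g'^{-1}r_t$, and we have $dy/dt=y+O(1/M)$. Thus $y$ moves with speed $O(M)$, and the direction from $g'o$ to $r_t^\perp$ with speed $O(M^{-2})$. So $W$ is $O(1/\delta)$-Lipschitz in $t$.

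Put $\overline W(t):=\int_KW(k,t)\,dk$ and $\Phi(m):=\gamma_n\theta m^{17}\,\overline W(t(m))$. We compare
$$
\Sigma_1(\alpha):=\sum_{\text{roots }r}W(r)\chi(\alpha\deg r)\quad\text{and}\quad
\Sigma_2(\alpha):=\sum_{m>0}\sigma(m)\Phi(m)\chi(\alpha m).
$$
By~\eqref{eq:WF}, their $d$th Fourier coefficients are the sum and the main term in Proposition~\ref{prop:fixed}, up to $O(d^{17}/Z)$. Hence it suffices to prove that
\begin{equation}\label{eq:L1}
\int_0^1|\Sigma_1-\Sigma_2|\,d\alpha\ll d^{17-c}.
\end{equation}
Let $Y$ be a small positive power of $d$. The \emph{major arcs} consist of the $\alpha=l/q+\beta$ with $q\le Y$ and $|\beta|\le Y/d$. Their measure is $O(Y^3/d)$. The remaining $\alpha$ form the \emph{minor arcs}.

\smallskip
\emph{Step 2: the major arcs.}
Divide $[d/2,2d]$ into $O(Y^5)$ intervals of length at most $d/Y^5$, and each interval into residue classes modulo $q$. When the degree $m$ runs over one piece, $\chi(\alpha m)$ and $W(k,t(m))$ vary by $O(\tau^CY^{-4})$. On each piece we apply Lemma~\ref{lem:prog} to $W(\cdot,t)-\overline W(t)$ for one value of $t$. Together with Lemma~\ref{lem:R} (1), this gives
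$$
\Sigma_1(\alpha)-\Sigma_2(\alpha)\ll d^{18}(\tau^CY^{-4}+Y^6d^{-c}),
$$
where $c$ does not depend on $Y$. If $Y\le d^{c/10}$, the major arcs contribute $O(\tau^Cd^{17}/Y)$ to~\eqref{eq:L1}.

\smallskip
\emph{Step 3: the sum $\Sigma_1$ on the minor arcs.}
The image of the measure $\psi^{-1}H(k)\,du\,dk$ under $(k,u)\mapsto ka_{\tau/2}u$ has a density $\rho$ with respect to the Haar measure of $G$. For a given $g$, the set of $k$ for which $x_{\tau/2}(k)$ is within $1$ of $go$ has measure $O(M^{-18})$. Hence $\rho\ll\tau^C$. Moreover, $\rho(g)\ne0$ implies $|g^{-1}h|\ll M$. Unfolding $W(r)=\int_G\rho(g)b(g,r)\,dg$ and putting $y=\gamma r$, we obtain
$$
\Sigma_1(\alpha)=\int_{\Gamma\backslash G}\ \sum_{\gamma\in\Gamma}\ \sum_{\text{roots }y}\rho(\gamma^{-1}g)\,b(g,y)\,\chi(\alpha\intf{\gamma h,y})\,dg.
$$
Each vector $x=\gamma h$ arises from $O(1)$ elements $\gamma$. The factor $\kappa$ ensures that $\lambda(go)\ge1/Z$, and we have $\vol(\Gamma\backslash G)\ll\tau^C$. By Dirichlet's theorem, every $\alpha$ has the form required in Lemma~\ref{lem:bil}, and hence $\Sigma_1(\alpha)\ll d^{18+o(1)}\Delta^{-8}$. On the minor arcs we have $\Delta>Y$. The integral of $|\Sigma_1|$ over them is therefore
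$$
\ll\frac{d^{18+o(1)}}Y\sum_{q\ge1}q^{-6}\int_{\R}\frac{d\beta}{(1+d|\beta|)^7}\ll\frac{d^{17+o(1)}}Y.
$$

\emph{Step 4: the sum $\Sigma_2$ on the minor arcs.}
By~\eqref{eq:A}, we can write $\sigma=\sum_j\sigma_j$, where $\sigma_j$ has period $\nu j$ and is $O(j^{-7})$. Hence the part of $\Sigma_2$ that comes from $\sigma_j$ is a linear combination of translates of $\hat\Phi(\beta):=\sum\Phi(m)\chi(\beta m)$ by fractions with denominator $\nu j$. The coefficients have total size $O(j^{-6})$.

The function $\Phi$ is supported in $[d/2,2d]$, and satisfies $\Phi\ll d^{17}$ and $\Phi(m+1)-\Phi(m)\ll\tau^Cd^{16}$. By Parseval's identity and the Cauchy--Schwarz inequality,
$$
\int_0^1|\hat\Phi|\,d\beta\ll\tau^Cd^{17},\qquad\int_{Y/d\le|\beta|\le1/2}|\hat\Phi|\,d\beta\ll\tau^Cd^{17}Y^{-1/2}.
$$
We use the second bound when $\nu j\le Y$, and the first otherwise. Thus the integral of $|\Sigma_2|$ over the minor arcs is $O(\tau^Cd^{17}Y^{-1/2})$. This proves~\eqref{eq:L1}. \qed

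\section{Surfaces with many curves of degree $d$}\label{sec:proofs}
\subsection{The upper bound}
Let $X$ be any $K3$ surface of degree $2n$. If its Picard number is at most $19$, then $N(X,d)=o(d^{17}/\tau)$ by Lemma~\ref{lem:slice}. The same holds if the Picard number is $20$ and $D>\tau^3$. Indeed, we use Lemma~\ref{lem:R} (1) when $D$ is at most a small power of $d$, and Lemma~\ref{lem:slice} otherwise.

Now suppose that $D\le\tau^3$, and that $\omega(k_r)=1$ for every class $r$ of a smooth rational curve of degree $d$. For example, we can take $\omega=1$. By Lemma~\ref{lem:crit}, such a class satisfies $F_{\Xi^+}(k_r)=\kappa(x_{\tau/2}(k_r))$. By Propositions~\ref{prop:poisson} and~\ref{prop:fixed}, applied with $\Xi$ and $\omega$ both equal to $1$, the sum of $1-\kappa(x_{\tau/2}(k_r))$ over all roots of degree $d$ is $O(d^{17}/Z)$. Applying the two propositions to $\Xi^+$, we obtain
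\begin{equation}\label{eq:upper}
N(X,d)\le\frac{\gamma_n d^{17}}{\tau}\Bigl(\sigma(d)\,\theta\tau\,e^{-(1-2\varepsilon)\theta\tau}\int_K\omega\,dk+o(1)\Bigr),
\end{equation}
uniformly in $X$. We have $ue^{-(1-2\varepsilon)u}\le1/((1-2\varepsilon)e)$ for all $u>0$, and $\varepsilon$ is arbitrary. Hence
$$
N_{2n}(d)\le(1+o(1))\,\frac{\gamma_n\mathfrak S_n(d)\,d^{17}}{e\,\tau}.
$$

\subsection{The lower bound}
We first choose a pair $(P,h)$ such that
\begin{equation}\label{eq:choice}
\sigma(d)=\mathfrak S_n(d)+O(\varepsilon),\qquad\theta\tau=1+O(\varepsilon).
\end{equation}
Start with a pair satisfying the first condition, and let $(g_{ij})$ be its Gram matrix in a basis beginning with $h$. Choose an integer $j_0>1/\varepsilon$. The number $\nu$, and the terms of~\eqref{eq:A} with $j\le j_0$, depend only on $(g_{ij})$ modulo $2n\cdot j_0!$. The other terms add up to $O(\varepsilon)$. So we may assume that all entries except $g_{33}$ are bounded in terms of $n$ and $\varepsilon$, and that the upper left $2\times2$ block is positive-definite. As $g_{33}$ increases in its residue class, $D=\nu^2\det P/2n$ runs through an arithmetic progression of bounded difference. Hence the second condition can be met for large $d$. In particular $D\asymp\tau^2$.

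Let $S_0$ be any lattice in the genus of $P(-1)\oplus E_8^2$. Gluing $S_0$ to $P$ gives the $K3$ lattice~\cite{Nik}. By the surjectivity of the period map, there is a $K3$ surface $X$ whose transcendental lattice is $h^\perp\subset P$. We call $S_0$ \emph{good} if it has no non-zero vector of squared length at most $8n$. In that case $h$ is orthogonal to no root, and we may assume that it is ample. There is also no isotropic $v\in S$ of degree $m\in\{1,2\}$, since $2nv-mh\in S_0$ would have squared length $2nm^2$. Hence $h$ is very ample~\cite{SD}, and $X$ is a $K3$ surface of degree $2n$ with pair $(P,h)$.

We choose $S_0$ at random in its genus, with weights proportional to $1/|\mathrm O(S_0)|$. Let $k\le2$. By Siegel's formula~\cite{Sie} and Lemma~\ref{lem:R} (3), the mean number of $k$-tuples in $S_0$ with a given non-degenerate Gram matrix $B$ is
\begin{equation}\label{eq:siegel}
\ll|\det B|^{(18-k)/2}\,D^{-k/2},
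\end{equation}
with a constant that depends only on $n$. In particular, $S_0$ is good with probability $1-O(\theta)$.

We call a root $r$ of degree $d$ \emph{obstructed} if the mirror of a root $r'\ne\pm r$ meets $I(r)$ at a time $t\in[0,\varepsilon\tau]\cup[(1-\varepsilon)\tau,\tau]$.

\begin{lemma}\label{lem:obs}
For large $d$, there exists a good $S_0$ for which the number of obstructed roots is $O(\varepsilon)\,\theta d^{17}$.
\end{lemma}
\begin{proof}
Suppose first that $h,r,r'$ are linearly independent. The vectors
$$
s=2nr-dh,\qquad s'=2nr'-(\deg r')h
$$
of $S_0$ have a non-degenerate Gram matrix $B$, which is determined by the integers $\deg r'$ and $\intf{r,r'}$. Since the mirror of $r'$ is met at time $t$, we have
$$
\pm k_r^{-1}r'=\sqrt{2-|y|^2}\,a_te_1+y,\qquad y\perp e_0,e_1,\quad|y|\le\sqrt2.
$$
Hence $\det B\ll d^2$, $|\deg r'|\ll e^t$ and $|\intf{r,r'}|\ll e^{\tau-t}$. So $O(d)$ matrices $B$ occur for each unit interval of $t$. By~\eqref{eq:siegel} and~\eqref{eq:choice}, the mean number of such pairs $(r,r')$ is
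$$
O(\varepsilon)\,\tau\cdot d\cdot d^{16}/D=O(\varepsilon)\,\theta d^{17}.
$$
By Markov's inequality, the number of pairs satisfies a bound of this form for some good $S_0$.

Suppose next that $r'$ lies in the plane spanned by $h$ and $r$. The lattice points of this plane are $\Z h\oplus\Z v$ for some $v$, and we may write $r=ih+mv$ with $m\ge1$. Choose the sign of $r'$ so that $\deg r'>0$, and write $r'=-af_r+br$. Since $\intf{r',f_r}\le0$ and $r'\ne\pm r$, we have $a=j/m$ for an integer $j\ge1$. Also $2b=-\intf{r,r'}$ is an integer. Put $N:=\intf{f_r,f_r}=2n+d^2/2$. The conditions $\intf{r',r'}=-2$ and $\deg r'>0$ read
$$
b^2=1+a^2N/2,\qquad bd>aN.
$$
They imply $d^2>2na^2N$, and hence $nj^2<m^2$. Therefore
$$
0<(2bm)^2-(jd)^2=4m^2+4nj^2<8m^2.
$$
This difference of squares of integers exceeds $2jd$, so that $m>\sqrt d/2$. Thus $s/m=2nv-(\deg v)h$ is a vector of $S_0$ of length $O(\sqrt d)$, and its direction determines $r$. There are only $O(d^{19/2})$ such vectors.
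\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $X$ as in Lemma~\ref{lem:obs}, and let $\omega=1$. If $F_{\Xi^-}(k_r)>0$, then no mirror meets $I(r)$ at a time in $[\varepsilon\tau,(1-\varepsilon)\tau]$. If, in addition, $r$ is not obstructed, then $r$ is the class of a smooth rational curve by Lemma~\ref{lem:crit}. By Propositions~\ref{prop:poisson} and~\ref{prop:fixed}, and by~\eqref{eq:choice},
$$
N(X,d)\ge\sum_{\deg r=d}F_{\Xi^-}(k_r)-O(\varepsilon)\,\theta d^{17}=(1+O(\varepsilon))\,\frac{\gamma_n\mathfrak S_n(d)\,d^{17}}{e\,\tau}
$$
for large $d$. Since $\varepsilon$ is arbitrary and $\tau\sim\log d$, this matches the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
By the first paragraph of this section, the surface $X_d$ has Picard number $20$ and satisfies $D\le\tau^3$ for large $d$. We compare~\eqref{eq:upper} with Theorem~\ref{thm:main}, and let $\varepsilon$ tend to $0$.

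The function $ue^{-u}$ attains its maximum only at $u=1$. Taking $\omega=1$, we conclude that $\theta\tau\to1$ and $\sigma(d)/\mathfrak S_n(d)\to1$. The first relation is (2).

The number $\nu$ divides $\gcd(d,2n)$. If it were a proper divisor, we would have $\sigma(d)\le\frac12\zeta(7)^2\,\mathfrak S_n(d)$, contrary to the second relation. Since $\deg S=\nu\Z$, this proves (1).

Finally, suppose that infinitely many $X_d$ contain a smooth rational curve of bounded degree. Its mirror is at bounded distance from $o$. Hence there is a cap of fixed size consisting of directions whose rays leave the nef chamber in bounded time. For large $d$, this cap contains the direction of no smooth rational curve of degree $d$, by Lemma~\ref{lem:crit}. We can then use in~\eqref{eq:upper} a function $\omega$ with $\int\omega\,dk\le1-c_0$, where $c_0>0$ is independent of $d$ and $\varepsilon$. This contradicts Theorem~\ref{thm:main}, and (3) follows.
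\end{proof}

\end{document}
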